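\documentclass[pre,a4paper,onecolumn,notitlepage,nofootinbib]{revtex4-1}
\usepackage{amsmath,amssymb}
\newcommand{\A}{\mathsf{A}}
\newcommand{\B}{\mathsf{B}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\tb}{\tau_{\rm b}}
\newcommand{\eps}{\epsilon}
\newcommand{\II}{{\cal I}}
\newcommand{\JJ}{{\cal J}}
\newcommand{\KK}{{\cal K}}
\newcommand{\MM}{{\cal M}}
\newcommand{\OO}{{\cal O}}
\newcommand{\PP}{{\cal P}}
\newcommand{\UU}{{\cal U}}
\newcommand{\arr}[4]{\begin{pmatrix}#1&#2\\#3&#4\end{pmatrix}}
\newcommand{\head}[1]{\medskip\noindent{\bf #1.}}
\newcommand{\pf}{\smallskip\noindent{\it Proof. }}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\adj}{adj}
\DeclareMathOperator{\ran}{ran}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\diag}{diag}

\begin{document}

\title{\bf The eigenvector correlator for products and sums of free non-hermitian random matrices}
\author{Claude}
\date{Autonomous unpublished manuscript}


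\begin{abstract}
The product of the off-diagonal elements of the $2\times2$ Green's function of a non-hermitian random matrix is expected to equal the Chalker--Mehlig correlator of left and right eigenvectors. We prove this for $AUBU^*$ and $A+UBU^*$, where $U$ is a Haar unitary and $A,B$ are arbitrary bounded matrices with non-scalar limits. The convergence is locally uniform. It holds wherever the off-diagonal elements do not vanish, apart from explicit exceptions, and the limit can be read off from the multiplication law. We prove the same formula for general polynomials at points which satisfy an irreducibility condition. The constant in the formula comes from Crofton's formula on a projective line of rank one perturbations.
\end{abstract}

\maketitle

\section{Introduction}

The spectrum of a non-hermitian matrix is only a part of its spectral data. The other part is the geometry of its left and right eigenvectors, which determines how the eigenvalues respond to perturbations. The $2\times2$, or quaternionic, Green's function \cite{JNPZ,FZ,CW} is meant to capture both. Burda, Janik and Nowak \cite{BJN} extended this formalism from sums to products of arbitrary free matrices. For a positive value of the regulator $\eps$ the formalism is now a rigorous part of operator-valued free probability \cite{BMS,BSS}.

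Two predictions concern the limit $\eps\to0$, and both are stated in \cite{BJN} for general ensembles. The first is that the diagonal element gives the eigenvalue density. This has been proved for isotropic matrices \cite{GKZ} and, recently, for polynomials in Gaussian matrices \cite{HAN,CKMYZ}. The second is due to Janik, N\"orenberg, Nowak, Papp and Zahed \cite{JNNPZ}. It says that the product of the off-diagonal elements gives the correlator of Chalker and Mehlig \cite{CM}, which is the eigenvalue density weighted by squared condition numbers.

The second prediction is widely used \cite{BNST,NT} and much less understood. Its derivations remove the regulator at finite matrix size $N$, and then factorize an average in a way that is justified when $N\to\infty$ is taken first. This step can fail: we shall see a unitarily invariant ensemble for which the prediction is wrong by a factor of two. To our knowledge, the correlator has been computed without this step only in models with a Gaussian or determinantal structure. These include the Ginibre ensemble \cite{CM,WS,BD,FYO}, its elliptic and deformed versions \cite{CFW,ZHANG}, products of Ginibre matrices \cite{BSV}, and the spherical and truncated unitary ensembles \cite{DUB}. For matrices with independent entries, Osman \cite{OSMAN} proved universality of the overlaps in distribution. None of these results applies to two general matrices in random relative position, which is the setting of the multiplication law.

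In this work we prove the second prediction in that setting. The idea is the following. Along a line of rank one perturbations a determinant is an affine function, so it has exactly one zero. We show that for large $N$ the density of this zero is constant on the corresponding projective line. Since its total mass is one, the constant is known. The eigenvector correlator is a sum of $N^2$ such densities.

In Section \ref{main} we state the results. In Section \ref{free} we relate the multiplication law at $\eps=0$ to the Green's function, and we determine when it has a solution. Section \ref{finite}, the main part of the paper, computes the correlator for large finite $N$. Section \ref{examples} contains examples, and we close with a summary.

\section{Main results}\label{main}

Let $A,B$ be deterministic $N\times N$ matrices with bounded norms, which converge in $*$-moments to operators $a,b$. We take $a,b$ to be $*$-free in a von Neumann algebra with a faithful normal tracial state $\tau$. Let $U$ be a Haar unitary, and let $\langle\ldots\rangle$ denote the average over $U$. Consider
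\[
X=AUBU^*\qquad\mbox{or}\qquad X=A+UBU^* .
\]
By asymptotic freeness \cite{VOI}, $X$ converges in $*$-moments to $x=ab$ or $x=a+b$. Minus the product of the off-diagonal elements of the limiting Green's function is
\begin{equation}
C(z,\eps)=\Big(\eps\,\tau\big[((x-z)^*(x-z)+\eps^2)^{-1}\big]\Big)^2 .
\end{equation}
Let $P_i=|R_i\rangle\langle L_i|$ be the spectral projector of a simple eigenvalue $\lambda_i$ of $X$. The eigenvector correlator is
\begin{equation}
\OO_N(z)=\frac1{N^2}\Big\langle\sum_i O_i\,\delta^{(2)}(z-\lambda_i)\Big\rangle,\qquad O_i=\Tr P_i^*P_i=\langle L_i|L_i\rangle\langle R_i|R_i\rangle .
\end{equation}

We call $z$ {\it symmetric} if $a$ and $b$ are both normal and one circle of the Riemann sphere contains both the spectrum $\sigma(b)$ and the set $z/\sigma(a)$. For the sum, the second set is $z-\sigma(a)$. The basic example is a real $z$ for hermitian $a$ and $b$. If one of the two operators is not normal, there are no symmetric points.

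\head{Theorem 1} {\it Suppose that neither $a$ nor $b$ is a scalar. There is a finite set $\Xi\subset\CC$ with the following property. If $z_0\notin\Xi$ is not symmetric and $\limsup_{\eps\to0}C(z_0,\eps)>0$, then in a neighbourhood of $z_0$ the limit $C(z)=\lim_{\eps\to0}C(z,\eps)$ exists and is finite, and
\begin{equation}
\lim_{N\to\infty}\OO_N(z)=\frac1\pi\,C(z)\label{rule}
\end{equation}
uniformly in this neighbourhood.}

\medskip
For the product, $\Xi$ contains $0$ and the points $\alpha\beta$ for which the kernels of $a-\alpha$ and $b-\beta$ have total trace at least one. For the sum it contains the corresponding points $\alpha+\beta$. If both $a$ and $b$ satisfy quadratic equations, at most two further points are added. The theorem also applies conditionally to random $A,B$ which are independent of $U$ and satisfy the hypotheses almost surely.

Theorem 1 follows from a statement about polynomials, which also gives the value of $C$. Let $A$ and $B$ now stand for two finite families of bounded matrices, each converging in joint $*$-moments. Let $\A_0$ be a $k\times d$ matrix of $*$-polynomials in $A$, where $1\le k<d$. Let $\B$ be a $d\times k$ matrix of $*$-polynomials in $B$ with first row $(1,0,\ldots,0)$. We let $U$ act on each block separately. Assume that the $k\times k$ block matrix $\A_0U\B U^*$ becomes unitriangular when its first row and column are removed, and let $X$ be the Schur complement of this corner. Let $\A=\A_z$ be obtained from $\A_0$ by subtracting $z$ from the $11$ block. Then
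\[
(X-z)^{-1}=\big((\A U\B U^*)^{-1}\big)_{11}.
\]
By the usual linearization, every $*$-polynomial in $A$ and $UBU^*$ has such a presentation. For the product and the sum we take $k=1$, $d=2$ and
\begin{equation}
\B=\binom1B,\qquad \A=(-z,\,A)\quad\mbox{or}\quad\A=(A-z,\,1).\label{pres}
\end{equation}
We assume that $\A\A^*$ and $\B^*\B$ are bounded below uniformly in $N$ at the point considered, and we use the same letters $\A,\B$ for the limiting operators.

Let $\tb$ be the block trace, which applies $\tau$ to each block. We use the multiplication law in the following form, with two unknown positive definite $d\times d$ matrices $V,W$:
\begin{equation}
\tb(\A^*K_A^{-1}\A)=(V+W^{-1})^{-1},\qquad \tb(\B K_B^{-1}\B^*)=(W+V^{-1})^{-1},\label{law}
\end{equation}
where $K_A=\A V\A^*$ and $K_B=\B^*W\B$. Each equation involves only one of the two families. A solution is the counterpart of the non-holomorphic solution of \cite{BJN}. Solutions come in curves $(tV,W/t)$, $t>0$.

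We call $z$ {\it regular} if (\ref{law}) has a solution and if the limiting operators satisfy, for $h\in M_d(\CC)$:
\begin{itemize}
\item[(R1)] if $h$ preserves both $\ran\B$ and $\ker\A$, then $h$ is a scalar;
\item[(R2)] if the sesquilinear form of $h$ vanishes on both $\ran\B$ and $\ker\A$, then $h=0$.
\end{itemize}
The first condition is irreducibility. The second excludes a hidden hermiticity.

\head{Theorem 2} {\it Every regular point is the centre of a disc of regular points on which
\begin{equation}
C(z)=\lim_{\eps\to0}C(z,\eps)=\tau\big((K_A^{-1})_{11}\big)\,\tau\big((K_B^{-1})_{11}\big)>0\label{Cval}
\end{equation}
and on which the following holds for large $N$. The eigenvalues of $X$ in the disc are almost surely simple. The equations (\ref{law}), written for the $N\times N$ matrices with $\tau=N^{-1}\Tr$, have solutions which converge to a solution for the limiting operators. If $K_{A,N},K_{B,N}$ are the resulting matrices, then
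\begin{equation}
\Big\langle\sum_i|(Up)^*P_iq|^2\,\delta^{(2)}(z-\lambda_i)\Big\rangle=\frac{1+o(1)}\pi\;\big(p^*(K_{B,N}^{-1})_{11}p\big)\big(q^*(K_{A,N}^{-1})_{11}q\big)\label{iso}
\end{equation}
uniformly in $z$ and in deterministic unit vectors $p,q\in\CC^N$.}

\medskip
Summing (\ref{iso}) over $p$ and $q$ in an orthonormal basis gives (\ref{rule}). Thus the multiplication law determines the mean square of every matrix element of the spectral projectors.

\section{The multiplication law and the Green's function}\label{free}

\subsection{Preliminaries}

We identify $h\in M_d(\CC)$ with $h\otimes1$. For a square block matrix we put $\tau(M)=\Tr\tb(M)$, and for any block matrix $\|M\|_2^2=\tau(M^*M)$. Positive constants $c$, and the constants implied in $O$, $\lesssim$ and $\asymp$, do not depend on $N$ or $\eps$. In this section we work with the limiting operators, and we may take the ambient algebra to be a II$_1$ factor.

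We first check that any solution of a regularized law gives the true Green's function. This is a form of subordination \cite{BMS}. The proof uses the expansion in centred variables of Haagerup and Lehner \cite{HAA,LEH}.

\head{Lemma 1} {\it Let $T_A,T_B\ge0$ be scalar $k\times k$ matrices. Let $V,W>0$ solve (\ref{law}) with $K_A=T_A+\A V\A^*$ and $K_B=T_B+\B^*W\B$. If
\[
H=\arr{T_A}{\A\B}{-(\A\B)^*}{T_B}
\]
is invertible, then the diagonal blocks of $H^{-1}$ have the same block traces as $K_A^{-1}$ and $K_B^{-1}$.}

\pf Put $g=(1+WV)^{-1}$. The right hand sides of (\ref{law}) are $G_A=gW$ and $G_B=Vg$. The hermitian matrices
\[
\alpha=\A^*K_A^{-1}\A-G_A,\qquad\beta=(g^*)^{-1}(\B K_B^{-1}\B^*-G_B)g^{-1}
\]
have centred entries. From $\A V\A^*\le K_A$ we get $\tb(\alpha V\alpha)\le G_A-G_AVG_A=gWg^*$. In the same way $\tb(\beta gWg^*\beta)\le V$. By freeness, the words $\omega_j=(-\beta\alpha)^j$ are mutually orthogonal and satisfy $\tb(\omega_jV\omega_j^*)\le V$. Hence $\omega_j\to0$ weakly in $L^2$.

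Write $H=K-D\Sigma D^*$, where $K=K_A\oplus K_B$, $D=\A\oplus\B^*$ and
\[
\Sigma=\arr{V}{-1}{1}{W},\qquad M:=\Sigma^{-1}-D^*K^{-1}D=\arr{-\alpha}{g}{-g^*}{-g^*\beta g}.
\]
Then $M$ is invertible and $H^{-1}=K^{-1}+K^{-1}DM^{-1}D^*K^{-1}$. The upper left block $m$ of $M^{-1}$ obeys $m=-\beta-\beta\alpha m$, so $m=-\sum_{0\le i<j}\omega_i\beta+\omega_jm$. The entries of $\omega_i\beta$ are orthogonal to the algebra generated by $a$. Letting $j\to\infty$, we see that so are the entries of $m$. This proves the claim for the first block, and the second is treated symmetrically. $\square$

\subsection{Balanced form and stability}\label{stab}

Let $V,W$ solve (\ref{law}) at a regular point. Put
\begin{equation}
S=(W+V^{-1})^{1/2},\qquad\Gamma=S^{-1}WS^{-1},\qquad\Gamma'=1-\Gamma,\qquad F=S\B K_B^{-1/2}.\label{frame}
\end{equation}
Choose a $d\times(d-k)$ block matrix $E$ with range $S\ker\A$ and $E^*\Gamma'E=1$. Then $EE^*=S(V-V\A^*K_A^{-1}\A V)S$, and (\ref{law}) takes the {\it balanced} form
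\begin{equation}
F^*\Gamma F=1,\qquad E^*\Gamma'E=1,\qquad\tb(FF^*)=\tb(EE^*)=1.\label{bal}
\end{equation}

The regularized law with $T_A=\eps_1e_{11}$ and $T_B=\eps_2e_{11}$ describes the critical points in $(V,W)$ of
\[
\Phi=\tau\log(\eps_1e_{11}+\A V\A^*)+\tau\log(\eps_2e_{11}+\B^*W\B)-\log\det(1+VW).
\]
This function is invariant under $(V,W,\eps_1,\eps_2)\mapsto(tV,W/t,t\eps_1,\eps_2/t)$.

\head{Lemma 2} {\it At a regular point and for $\eps_1=\eps_2=0$, the kernel of the Hessian of $\Phi$ in $(V,W)$ is the scaling direction.}

\pf Keep $S$ fixed and use the variables $\Gamma_1=S^{-1}WS^{-1}$ and $\Gamma_2=S^{-1}V^{-1}S^{-1}$. The two components of the gradient are
\[
\tb\big(F(F^*\Gamma_1F)^{-1}F^*\big)-(\Gamma_1+\Gamma_2)^{-1},\qquad\tb\big(E(E^*\Gamma_2E)^{-1}E^*\big)-(\Gamma_1+\Gamma_2)^{-1}.
\]
A hermitian variation $(h_1,h_2)$ in the kernel therefore satisfies
\[
\tb(FF^*h_1FF^*)=\tb(EE^*h_2EE^*)=h_1+h_2=:g .
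\]
Expanding the squares with the help of (\ref{bal}) gives
\[
\|\Gamma^{1/2}(gF-FF^*h_1F)\|_2^2=\Tr(h_1g-\Gamma g^2),\qquad\|\Gamma'^{1/2}(gE-EE^*h_2E)\|_2^2=\Tr(h_2g-\Gamma'g^2).
\]
The right hand sides add up to zero. So $g$ preserves both ranges, and by (R1) it is a scalar $t$. Then the form $h_1-t\Gamma=-(h_2-t\Gamma')$ vanishes on both ranges. By (R2), $(h_1,h_2)=t(\Gamma,\Gamma')$. $\square$

\medskip
We apply the implicit function theorem on the slice $\Tr W={\rm const}$, and we do so twice.

First we vary $z$ and $N$. The functions $\Phi$ for finite $N$ converge locally uniformly with all derivatives, and they are exactly scale invariant. Hence (\ref{law}) has a nearby solution for all nearby $z$ and all large $N$, and these solutions converge. Conditions (R1) and (R2) say that certain quadratic forms in $h$ are positive definite, on $M_d(\CC)/\CC1$ and on $M_d(\CC)$ respectively. The coefficients of these forms converge too. So the conditions persist, with constants that do not depend on $z$ or $N$.

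Next we vary $\eps_1,\eps_2>0$, and obtain a critical point on the slice. Put $v_i=\partial\Phi/\partial\eps_i$ there. As $\eps_1,\eps_2\to0$, the numbers $v_1,v_2$ tend to the two positive factors in (\ref{Cval}). By scale invariance, the point is a true critical point exactly when $\eps_1v_1=\eps_2v_2$. For small $\eps$, the intermediate value theorem gives such a pair with $\eps_1\eps_2=\eps^2$ and $\eps_1\asymp\eps_2$. Eliminating the unitriangular corners from $H$ leaves the invertible matrix
\[
\arr{\eps_1}{x-z}{-(x-z)^*}{\eps_2}.
\]
Lemma 1 now gives $C(z,\eps)=v_1v_2$, which proves (\ref{Cval}).

\subsection{Products and sums}

The next lemma reduces Theorem 1 to Theorem 2.

\head{Lemma 3} {\it Under the hypotheses of Theorem 1, the point $z=z_0$ is regular for the presentation (\ref{pres}).}

\pf We start with (R1). If a non-scalar $h$ preserves $\ran\B$, then $h_{12}b^2+(h_{11}-h_{22})b-h_{21}=0$. A non-scalar operator satisfies at most one quadratic equation up to a factor. So this fixes $h$ up to $h\mapsto sh+t$. If $h$ also preserves $\ker\A$, then $h_{21}a^2+z(h_{22}-h_{11})a-z^2h_{12}=0$ for the product, while for the sum $z-a$ obeys the equation of $b$. This leaves at most two values of $z$, which we put into $\Xi$.

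In (R2) we may take $h$ hermitian. If $h\neq0$ and $\B^*h\B=0$, then $b$ is an affine function of a unitary or of a hermitian operator, and its spectrum lies on the circle defined by $h$. The condition on $\ker\A$ says likewise that $a$ is normal and that $z/\sigma(a)$, or $z-\sigma(a)$, lies on the same circle. So (R2) can fail only at symmetric points.

It remains to solve (\ref{law}). Multiply $\B_1=\A^*$ and $\B_2=\B$ on the right by invertible elements of their own algebras, so that they become isometries. This does not affect (\ref{law}), and it changes the generalized singular values of $Y=\A\B$ by bounded factors. Hence $v=\eps\,\tau[(Y^*Y+\eps^2)^{-1}]$ satisfies $v\ge c$ along a sequence $\eps\to0$.

For a $2\times2$ matrix $T>0$ put $\phi_i(T)=\big[\tb(\B_i(\B_i^*T\B_i)^{-1}\B_i^*)\big]^{-1}-T$. The inverse exists because $a$ and $b$ are not scalars. By least squares,
\begin{equation}
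\xi^*\phi_i(T)\xi=\min\big\{\|T^{1/2}(f-\xi)\|_2^2:\ f\in\B_iL^2,\ \tb(f)=\xi\big\},\qquad\xi\in\CC^2.\label{ls}
\end{equation}
For the same reason $\B_iL^2$ contains no nonzero constant vector. It follows that $\lambda_{\min}(T)\lesssim\phi_i(T)\lesssim\lambda_{\max}(T)$. With $W_1=V$, $W_2=W$ and $T_A=T_B=\eps$, the regularized law reads
\begin{equation}
W_1^{-1}=\eps+\phi_2(W_2+\eps),\qquad W_2^{-1}=\eps+\phi_1(W_1+\eps).\label{fix}
\end{equation}
Brouwer's theorem, applied on $\{c_\eps\le W_i\le1/\eps\}$ with a small $c_\eps>0$, gives a solution. By Lemma 1,
\[
v=\Tr(W_2+W_1^{-1})^{-1}=\Tr(W_1+W_2^{-1})^{-1}.
\]

Let $m_i\le M_i$ be the eigenvalues of $W_i$, and put $s_1=m_1M_2$, $s_2=m_2M_1$. From $v\ge c$ we get $M_i\gtrsim1$. Then (\ref{fix}) and the bounds on $\phi_i$ give $s_i\asymp1$. The law also implies $\Tr[(W_2+\eps)(W_2+W_1^{-1})^{-1}]=\tau(1)=1$. For $2\times2$ matrices the three trace identities become
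\begin{equation}
v\det(1+W_1W_2)=M_1(1+s_1)+m_1(1+s_2)=M_2(1+s_2)+m_2(1+s_1)=\frac{1-s_1s_2}\eps .\label{ident}
\end{equation}
In particular $M_1\asymp M_2$. If they stay bounded along a subsequence, then $m_1,m_2\gtrsim1$, and a limit point solves (\ref{law}).

Suppose instead that $M_i\to\infty$, and let $\xi_i$ be the corresponding unit eigenvectors. We pass to a subsequence along which all bounded quantities converge. By (\ref{ident}), $\Tr W_1W_2\lesssim M_1$, so $\xi_1^*\xi_2\to0$. By (\ref{ls}) and (\ref{fix}) there is $f\in\B_2L^2$ with $\tb(f)=\xi_1$ and $\|(W_2+\eps)^{1/2}(f-\xi_1)\|_2^2=1/M_1-\eps$. Therefore
\[
\|f\|_2^2\le\frac{1+s_2}{s_2+\eps M_1},\qquad\|\xi_2^*(f-\xi_1)\|_2\to0 .
\]
A weak limit of $f$ has the form $\xi\otimes w\in\B_2L^2$, where $\xi=\lim\xi_1$ and $\tau(w)=1$. Hence $\xi$ is proportional to some $(1,\beta)$, and $bw=\beta w$. By Cauchy--Schwarz, the trace of $\ker(b-\beta)$ is at least $\|w\|_2^{-2}\ge\lim(s_2+\eps M_1)/(1+s_2)$.

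Now exchange the indices. Since $\lim\xi_2\perp\xi$, we obtain a number $\alpha$ with $z=\alpha\beta$, or $z=\alpha+\beta$, such that the trace of $\ker(a-\alpha)$ is at least $\lim(s_1+\eps M_2)/(1+s_1)$. By (\ref{ident}),
\[
\frac{s_2+\eps M_1}{1+s_2}+\frac{s_1+\eps M_2}{1+s_1}=1+\frac{\eps(M_2-m_1)}{1+s_1}\ge1 .
\]
So $z\in\Xi$, contrary to the hypothesis. There are finitely many such pairs $\alpha,\beta$, because one of the two traces is at least $1/2$ and both are less than one. $\square$

\section{The eigenvector correlator for large finite $N$}\label{finite}

\subsection{Preliminaries}

From now on all blocks are $N\times N$ matrices, and $n=dN$. Let $F,E$ satisfy (\ref{bal}) with $\Gamma,\Gamma'\ge c$. Choose $F^\circ,E^\circ$ so that the $n\times n$ matrices $[\Gamma^{1/2}F,\Gamma'^{1/2}F^\circ]$ and $[\Gamma'^{1/2}E,\Gamma^{1/2}E^\circ]$ are unitary. With $\Delta=(\Gamma\Gamma')^{1/2}$ we have
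\[
F^{\circ*}\Delta F=0,\qquad E^{\circ*}\Delta E=0,\qquad\tb(F^\circ F^{\circ*})=\tb(E^\circ E^{\circ*})=1 .
\]
We assume the uniform versions of (R1) and (R2), which Section \ref{stab} provides near a regular point:
\begin{align}
\|F^{\circ*}\Delta hF\|_2^2+\|E^{\circ*}\Delta hE\|_2^2&\ge c\,\dist(h,\CC1)^2,\label{Q1}\\
\|F^*hF\|_2^2+\|E^*hE\|_2^2&\ge c\,\|h\|^2.\label{Q2}
\end{align}

A {\it neighbour} of $E$ is a matrix $\tilde E=\Gamma'^{-1/2}T\Gamma'^{1/2}E$, where $T$ is unitary and $T-1$ has rank at most two. We study the $n\times n$ matrix
\[
L=L(U)=[UF,\tilde E].
\]
For $v=(w,u)\in\CC^n$ put $f=Fw$ and $e=-\tilde Eu$, so that $Lv=Uf-e$. We also regard $f$ and $e$ as $N\times d$ matrices. Define the Gram matrix $G(f)=\tb(ff^*)$, and put $Q(v)=G(f)-G(e)$. The equation $Uf=e$ can be solved for $U$ exactly when $Q(v)=0$. We then write $G$ for the common Gram matrix, and we have $|v|^2=N\Tr G$ and $|u|^2=N\Tr\Gamma'G$.

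For hermitian $h$ we have $N\Tr hQ=v^*H_hv$, where $H_h=F^*hF\oplus(-\tilde E^*h\tilde E)$. Since $\|H_h\|\lesssim\|h\|$, it follows from (\ref{Q2}) that for large $N$
\begin{equation}
H_h\ \mbox{has at least $cN$ eigenvalues of modulus at least $c\|h\|$.}\label{rank}
\end{equation}

We call a solution $v$ of $Q=0$ {\it good} if $G>0$ and $Q$ is a submersion at $v$. The map $(v,U)\mapsto Lv$ is a submersion at every zero with good $v$. Indeed, variations of $U$ span the kernel of the derivative of the Gram map at $e$, and variations of $v$ span the rest. Let $\UU$ be the set of $U$ for which $\ker L$ is spanned by one good vector. On $\UU$ the map $U\mapsto\det L\in\CC$ is therefore a submersion, and we write $\delta(\det L)\,dU$ for its coarea measure on $\UU$. The aim of this section is the following statement.

\head{Proposition} {\it Uniformly over all such $F,E$, all neighbours $\tilde E$, all unit vectors $\eta\in\CC^n$ and all $y\in\CC^n$ with $y^*\Gamma'y=1$ and $y^*\Gamma'\tilde E=0$,}
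\begin{equation}
\II(\tilde E,\eta,y):=\int|\eta^*\adj(L)\,y|^2\,\delta(\det L)\,dU\ \longrightarrow\ \frac1\pi\qquad(N\to\infty).\label{core}
\end{equation}

\subsection{The Kac--Rice formula}

We count zeros by the double fibration method \cite{BCSS}. A Kac--Rice approach to eigenvectors of Gaussian ensembles was developed by Fyodorov \cite{FKR}. We must first show that null vectors which are not good can be ignored.

Suppose that $G$ has rank $r<d$, and let $p$ project onto its range. Let $\chi_F$ project onto $\{w:pFw=Fw\}$, and define $\chi_E$ in the same way. Expanding the square gives
\[
\Tr\Gamma p-\tau(\chi_F)=\|\Gamma^{1/2}(pF-F\chi_F)\|_2^2\ge\|F^{\circ*}\Delta pF\|_2^2 .
\]
Adding the inequality for $E$ and using (\ref{Q1}), we get $\tau(\chi_F)+\tau(\chi_E)\le r-c$. For given $p$ the vector $v$ thus lies in a space of complex dimension at most $(r-c)N+O(1)$. For given $v$ the matrix $U$ lies in a coset of $U(N-r)$. Such pairs $(v,U)$ form a set of real dimension at most $N^2-2cN+O(1)$. If $G>0$ but $Q$ is not a submersion at $v$, then $H_hv=0$ for some $h\ne0$, and (\ref{rank}) gives the same bound. The pairs $([v],U)$ with good $v$ form a manifold of dimension $N^2-2$. In particular, $L$ is almost surely invertible.

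Now let the two subspaces depend semialgebraically on a complex parameter $s$. Let $D_s(U)$ be a polynomial in $s$ and $U$ which for each $s$ is a nonzero constant multiple of a determinant $\det L$ of the above kind. By the dimension count, almost surely every null vector at every $s$ is good. The good triples $(s,[v],U)$ form a manifold of dimension $N^2$. Its projection to $U(N)$ is critical where the kernel has dimension at least two, or where $\partial_sD_s=0$. By Sard's theorem all zeros of $s\mapsto D_s(U)$ are almost surely simple, and the area formula gives, for $\varphi\ge0$,
\begin{equation}
\Big\langle\sum_{s:\,D_s=0}\varphi(s,U)\Big\rangle=\int d^2s\int\varphi\,|\partial_sD_s|^2\,\delta(D_s)\,dU.\label{KR}
\end{equation}

Next we write $\II$ as an integral over null vectors. If $\varphi(tv,U)=|t|^2\varphi(v,U)$ for complex $t$, and $\int_0^\infty\chi=1$, then
\begin{equation}
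\frac1\pi\int\varphi(v,U)\,\chi(|v|^2)\,\delta(Lv)\,dv\,dU=\int\varphi(v_0,U)\,\delta(\det L)\,dU,\label{lift}
\end{equation}
where $U$ runs over $\UU$ and $v_0$ is a unit null vector. To see this, use bases in which $L=\sigma\oplus L'$ with $\sigma$ near zero. Then $\delta(Lv)=|v_1|^{-2}\delta(\det L)\delta(v')$.

Put $\hat u=u/|u|$ and $E^u=\tilde E+(y-\tilde E\hat u)\hat u^*$. This matrix is $\tilde E$ with the direction $e$ replaced by $y$, and it still satisfies $E^{u*}\Gamma'E^u=1$. If $Lv=0$, then $\adj(L)y$ is a multiple of $v$ and $\det[UF,E^u]=(0,\hat u)^*\adj(L)y$. Hence
\[
|\eta^*\adj(L)y|^2=\frac{|\eta^*v|^2}{|u|^2}\,\big|\det[UF,E^u]\big|^2 .
\]
For fixed $v$, the vector $Uf$ is uniformly distributed on the set of vectors with Gram matrix $G(f)$. Let $\gamma$ be the standard Gaussian measure on $\CC^n$. The density of the Gram matrix of a vector with law $\gamma$ is the Wishart density
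\begin{equation}
p_N(G)=p_N(1)\,e^{-N(\Tr G-d)}\det G^{\,N-d},\qquad p_N(1)\sim(N/2\pi)^{d^2/2}.\label{wis}
\end{equation}
Since $|v|^2=N\Tr G$, we find $\langle\delta(Lv)\rangle\,dv=\delta(Q)\,p_N(G)^{-1}\gamma(dv)$. Fix a continuous probability density $\chi_0$ supported in $[-1,1]$, and take $\chi(r)=N^{-1/2}\chi_0((r-n)/\sqrt N)$ in (\ref{lift}). We obtain the exact formula
\begin{equation}
\II=\frac1\pi\int\frac{|v|^2}{|u|^2}\,\frac{D(v)}{\sqrt N}\,\mu_N(dv),\label{exact}
\end{equation}
where
\begin{equation}
D(v)=\Big\langle\big|\det[UF,E^u]\big|^2\ \Big|\ Uf=e\Big\rangle,\qquad
\mu_N(dv)=\chi_0\big(\sqrt N(\Tr G-d)\big)\,|\eta^*v|^2\,\frac{\delta(Q)}{p_N(G)}\,\gamma(dv).
\end{equation}

Gaussian integrals against $\delta(Q)$ may be evaluated by Fourier inversion. Indeed, for a weight $e^{-|v-v_0|^2/r^2}$ the Fourier integral converges absolutely by (\ref{rank}). It shows that $Q$ has a continuous density bounded by $O_N(r^{2n-2d^2})$, uniformly in $v_0$. The solutions of $Q=0$ which are not good form a semialgebraic set of codimension at least $cN$. Covering it by balls of radius $r\to0$, we see that no mass of an approximate delta function accumulates there.

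\subsection{The average over null vectors}

The factor $1/p_N(G)$ is exponentially large away from $G=1$. The following inequality compensates for it. The choice of $W_G$ is the one in Lieb's triple matrix inequality \cite{LIEB}.

\head{Lemma 4} {\it Let $G>0$ have condition number $e^t$. Put $W_G=\int_0^\infty(G+s)^{-1}\Gamma(G+s)^{-1}ds$, and define $W'_G$ in the same way from $\Gamma'$. Then $W_G+W'_G=G^{-1}$, both terms are at least $cG^{-1}$, and}
\begin{equation}
\tau\log F^*W_GF+\tau\log E^*W'_GE+\log\det G\ \gtrsim\ \min(t,t^2).\label{ent}
\end{equation}

\pf The first two claims follow from $\int_0^\infty(G+s)^{-2}ds=G^{-1}$. Put $T=(F^*W_GF)^{-1}$ and $R_s=(G+s)^{-1}$. By (\ref{bal}),
\[
\big\|\Gamma^{1/2}\big(F(T+s)^{-1/2}-R_sF(T+s)^{1/2}\big)\big\|_2^2=\tau\big[(T+s)^{-1}\big]-2\Tr\Gamma R_s+s\Tr\Gamma R_s^2+\tau(TF^*R_s\Gamma R_sF).
\]
We integrate over $s>0$. Since $\tau(1)=k=\Tr\Gamma$, the right hand side gives $\tau\log F^*W_GF+\Tr\Gamma\log G$. On the left, multiplication by the contraction $F^{\circ*}\Gamma'^{1/2}$ kills the first term. So the left hand side is at least $s\|F^{\circ*}\Delta R_sF\|_2^2$. Add the same estimate for $E$ and use (\ref{Q1}). The left hand side of (\ref{ent}) is then at least a constant times
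\[
\int_0^\infty\Big(\frac1{1+s}-\frac1{e^t+s}\Big)^2s\,ds=t\coth\frac t2-2\ \gtrsim\ \min(t,t^2).\qquad\square
\]

We call a sequence of pairs $F,E$ {\it convergent} if $\Gamma$ converges, together with the normalized traces of all products of two blocks of $FF^*$ and of all products of two blocks of $EE^*$. Every sequence has a convergent subsequence.

\head{Lemma 5} {\it Along a convergent sequence, the total mass of $\mu_N$ tends to a finite limit $\mu_\infty$ which does not depend on the choice of $\tilde E$ and $\eta$. Moreover, $G\to1$ and $(v^*Mv-\Tr M)/N\to0$ in $\mu_N$-measure, for every bounded deterministic sequence of matrices $M$.}

\pf We first bound the tails. Cover the set $\{G>0:|\Tr G-d|\le N^{-1/2}\}$ by cells
\[
G=G_0^{1/2}(1+g)G_0^{1/2},\qquad\|g\|\le N^{-1/2},
\]
with centres $G_0$ in this set. Let $e^t$ be the condition number of $G_0$. Comparing volumes in the invariant metric on positive matrices, we need at most $O((j+1)^{d^2})e^{O(j/\sqrt N)}$ cells with $j\le\sqrt N\,t\le j+1$.

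Put $\Lambda=F^*W_{G_0}F\oplus\tilde E^*W'_{G_0}\tilde E$. On $\{Q=0\}$ we have $v^*\Lambda v=N\Tr G_0^{-1}G=N(d+\Tr g)$. On the cell, $(N-d)\log\det(1+g)=N\Tr g+O(1)$. So (\ref{wis}) gives there
\[
\frac{\gamma(dv)}{p_N(G)}\lesssim N^{-d^2/2}\,\det G_0^{\,-(N-d)}\;\pi^{-n}e^{-v^*\Lambda v}\,dv .
\]
We have $1\lesssim\Lambda\lesssim e^t$. Fourier inversion and (\ref{rank}) give
\[
\pi^{-n}\int|\eta^*v|^2\delta(Q)\,e^{-v^*\Lambda v}dv\lesssim\frac1{\det\Lambda}\int\Big(1+\frac{c\|h\|^2}{e^{2t}N^2}\Big)^{-cN}dh\lesssim\frac{(e^t\sqrt N)^{d^2}}{\det\Lambda}.
\]
Replacing $\tilde E$ by $E$ changes $\Lambda$ by a matrix of bounded rank. By interlacing, it changes $\log\det\Lambda$ by $O(1+t)$. Lemma 4 therefore bounds the mass of the cell by $\exp(O(1+t)-cN\min(t,t^2))$. Summing over cells, we see that $\mu_N(\sqrt N\|G-1\|>K)\to0$ as $K\to\infty$, uniformly for large $N$.

For the central part we may assume that $M$ is hermitian. Push the measure $N^{-d^2/2}|\eta^*v|^2\delta(Q)\gamma(dv)$ forward to the variables
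\[
g=\sqrt N\,(G(f)-1),\qquad r=(v^*Mv-\Tr M)/N .
\]
We compute its characteristic function at $(h',r')$ from
\[
N^{-d^2/2}\delta(Q)=(2\pi)^{-d^2}\int e^{i\sqrt N\Tr hQ}dh,\qquad\int|\eta^*v|^2e^{iv^*Hv}\gamma(dv)=\frac{\eta^*(1-iH)^{-1}\eta}{\det(1-iH)} .
\]
Here $H=N^{-1/2}H_h+N^{-1/2}(F^*h'F\oplus0)+r'M/N$. The numerator has modulus at most one and tends to one. In the denominator we expand the logarithm to second order, and use $\tb(FF^*)=1$ and $\tb(\tilde E\tilde E^*)=1+O(1/N)$. By (\ref{rank}) the integrand is at most $(1+c\|h\|^2/N)^{-cN}$ for large $\|h\|$. So the characteristic function converges to
\[
(2\pi)^{-d^2}\int\exp\Big(-\frac12\lim\|F^*(h+h')F\|_2^2-\frac12\lim\|E^*hE\|_2^2\Big)\,dh .
\]
This is continuous in $h'$ and does not depend on $r'$, $\tilde E$ or $\eta$. By L\'evy's theorem the measures converge weakly, and the limit is concentrated on $r=0$. The remaining factor $\chi_0(\Tr g)\,N^{d^2/2}/p_N(1+g/\sqrt N)$ converges locally uniformly. Together with the tail bound this proves the lemma. $\square$

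\subsection{The average of the determinant}

\head{Lemma 6} {\it Uniformly in good $v$, we have $D(v)=Z_N\JJ(v)+O(1)$. Here $0\le Z_N\lesssim\sqrt N$ depends only on $F$ and $E$, and $\JJ$ is bounded. Along a convergent sequence, $\JJ$ tends in $\mu_N$-measure to a constant $\JJ_\infty$ which does not depend on the choice of $\tilde E$, $\eta$ and $y$.}

\pf {\it Step 1: removing the complex conjugate.} The matrix $\Gamma'^{1/2}E^u$ is obtained from $\Gamma'^{1/2}E$ by a unitary which differs from one by bounded rank. We define $\Gamma^{1/2}E^{u\circ}$ by applying the same unitary to $\Gamma^{1/2}E^\circ$. Consider
\[
T=[\Gamma^{1/2}E^{u\circ},\Gamma'^{1/2}E^u]^*\;\Gamma'^{1/2}\Gamma^{-1/2}U\;[\Gamma^{1/2}F,\Gamma'^{1/2}F^\circ].
\]
Up to constant phases, its upper left block has determinant $\det\Gamma'^{N/2}\det[UF,E^u]$, and the lower right block of $(T^*)^{-1}$ has determinant $\det\Gamma^{N/2}\det[UF^\circ,E^{u\circ}]$. Jacobi's identity for complementary minors then gives, up to a constant phase,
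\begin{equation}
\big|\det[UF,E^u]\big|^2=\overline{\det U}^{\,d}\,\det[U\hat F,\hat E^u],\qquad\hat F=F\oplus F^\circ,\quad\hat E^u=E^u\oplus E^{u\circ}.\label{jac}
\end{equation}
We also put $\hat E=E\oplus E^\circ$.

{\it Step 2: integration over $U$.} Let $U'$ be Haar distributed in $U(m)$. Let $d\Pi$ be the invariant probability measure on orthogonal projections of rank $d$ in $\CC^{2d}$. The exterior powers satisfy
\begin{equation}
\big\langle\overline{\det U'}^{\,d}\,\wedge^j(1_{2d}\otimes U')\big\rangle=\delta_{j,dm}\;\nu_m\int\wedge^j(\Pi\otimes1_m)\,d\Pi,\qquad\nu_m\asymp m^{d^2}.\label{howe}
\end{equation}
This is a form of Zirnbauer's color-flavor transformation \cite{ZIR}. The left hand side is the projection onto the subspace on which $U(m)$ acts by $\det^d$. By skew Howe duality \cite{HOWE}, this subspace occurs for $j=dm$ only, and it is the irreducible $U(2d)$-module of highest weight $(m^d,0^d)$. It contains the line $\wedge^{dm}(\ran\Pi\otimes\CC^m)$. Schur's lemma gives (\ref{howe}), with $\nu_m$ equal to the dimension of the module. Its order follows from Weyl's formula.

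Let $\Theta$ be the projection in $\CC^N$ onto the span of the $d$ columns of $e$, and fix a unitary $R$ with $Rf=e$. Conditionally on $Uf=e$ we have $U=(\Theta+U')R$, where $U'$ is Haar distributed on $\ran(1-\Theta)$. The determinant on the right of (\ref{jac}) is a linear combination of minors of $1_{2d}\otimes U'$. Formula (\ref{howe}) replaces this matrix by $t\PP$, where $\PP=\Pi\otimes(1-\Theta)$, and extracts the highest possible power $t^{d(N-d)}$. Dividing the rows in $\ran\PP$ by $t$ and letting $t\to\infty$, we get
\begin{equation}
D(v)=\nu_{N-d}\,\Big|\int\det\MM'(\Pi)\,d\Pi\Big|,\qquad\MM'(\Pi)=\big[(\Theta+\PP)R\hat F,\ (1-\PP)\hat E^u\big].
\end{equation}
The matrix $\MM'$ differs from
\[
\MM(\Pi)=\big[\Pi R\hat F,\ (1-\Pi)\hat E\big]
\]
by a matrix of bounded rank and bounded norm. The determinant of $\MM$ depends on $v$ only through the factor $(\det R)^d$. We define $Z_N=\nu_{N-d}\,|\int\det\MM\,d\Pi|$.

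{\it Step 3: localization in $\Pi$.} We have $\MM^*\MM=\hat F^*\Pi\hat F\oplus\hat E^*(1-\Pi)\hat E$, and (\ref{bal}) gives $\Tr(\MM^*\MM-1)=0$. The matrix $\MM$ is unitary on the circle
\[
\Pi_\theta=\arr{\Gamma}{e^{i\theta}\Delta}{e^{-i\theta}\Delta}{\Gamma'} .
\]
Let $\rho$ be the distance from $\Pi$ to this circle. Among the blocks of $\MM^*\MM-1$ we find, up to sign, $F^*(\Pi_{11}-\Gamma)F$, $E^*(\Pi_{11}-\Gamma)E$, $F^{\circ*}\Pi_{21}F$ and $E^{\circ*}\Pi_{21}E$. By (\ref{Q1}) and (\ref{Q2}),
\[
\|\MM^*\MM-1\|_2^2\gtrsim\|\Pi_{11}-\Gamma\|^2+\dist(\Pi_{21},\CC\Delta)^2\gtrsim\rho^2 .
\]
The last step uses the relations $\Pi_{21}^*\Pi_{21}=\Pi_{11}-\Pi_{11}^2$ and $\Pi_{22}=\Pi_{21}\Pi_{11}^{-1}\Pi_{21}^*$, valid for $\Pi_{11}$ near $\Gamma$. On bounded intervals $\log s\le s-1-c(s-1)^2$. Applying this to the squared singular values of $\MM$ and of $\MM'$ gives
\begin{equation}
|\det\MM|+|\det\MM'|\lesssim e^{-cN\rho^2}.\label{loc}
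\end{equation}
The circle has real codimension $2d^2-1$ in the Grassmannian. Hence $Z_N\lesssim\sqrt N$.

Near the circle, the ratio $\det\MM'/\det\MM=\det(1+\MM^{-1}(\MM'-\MM))$ is bounded and Lipschitz in $\Pi$, uniformly in $N$, because the perturbation has bounded rank. On the circle the ratio is constant, since a change of $\theta$ multiplies $\MM$ and $\MM'$ on both sides by the same diagonal unitaries. By (\ref{loc}), replacing the ratio by this constant costs $O(N^{d^2}\int\rho\,e^{-cN\rho^2}d\Pi)=O(1)$. This proves the first claim, with $\JJ=|\det\MM'(\Pi_0)|$.

{\it Step 4: the limit of $\JJ$.} The matrix $[\Pi_0R\hat F,(1-\Pi_0)\hat E^u]$ is also unitary. Multiplying $\MM'(\Pi_0)$ by its adjoint gives
\[
\arr{1}{\hat F^*R^*(\Pi_0\otimes\Theta)\hat E^u}{\hat E^{u*}((1-\Pi_0)\otimes\Theta)R\hat F}{1}.
\]
Let $\iota_f$ and $\iota_e=R\iota_f$ be the isometric polar factors of the $N\times d$ matrices $f$ and $e$. Then $\JJ$ is given by a determinant of fixed size $2d^2$:
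\[
\JJ=\big|\det\big(1-\Pi_0\KK_E(1-\Pi_0)\KK_F\big)\big|,\qquad\KK_F=\iota_f^*\hat F\hat F^*\iota_f,\quad\KK_E=\iota_e^*\hat E^u\hat E^{u*}\iota_e .
\]
The matrices $F^\circ F^{\circ*}$ and $E^{u\circ}E^{u\circ*}$ are affine functions of $FF^*$ and $E^uE^{u*}$, with coefficients determined by $\Gamma$. Furthermore
\[
E^uE^{u*}=\tilde E\tilde E^*+yy^*-ee^*/|u|^2 .
\]
The last term contributes to $\KK_E$ a continuous function of $G$ and $\Gamma$. The first two terms are deterministic, and their sum differs from $EE^*$ by bounded rank and norm. So, apart from continuous functions of $G$, the entries of $\KK_F$ and $\KK_E$ are quadratic forms $v^*Mv/N$ with bounded deterministic $M$. Along a convergent sequence $\Tr M/N$ has a limit which does not depend on $\tilde E$ or $y$. Lemma 5 completes the proof. $\square$

\subsection{Crofton's formula}

We can now prove the Proposition. It suffices to consider a convergent sequence along which $Z_N/\sqrt N$ converges. The factor $|v|^2/|u|^2=\Tr G/\Tr\Gamma'G$ is bounded and tends to $d/(d-k)$ in $\mu_N$-measure. By (\ref{exact}) and Lemmas 5 and 6,
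\[
\II(\tilde E,\eta,y)\to\II_\infty=\frac{d\,\mu_\infty\,\JJ_\infty}{\pi(d-k)}\,\lim\frac{Z_N}{\sqrt N}.
\]
The limit is the same for every choice of the sequence $(\tilde E,\eta,y)$, so the convergence is uniform in these arguments. We determine $\II_\infty$ without computing any of its factors.

Fix a unit vector $u_0$, and a vector $y$ with $y^*\Gamma'y=1$ and $y^*\Gamma'E=0$. Put $e_0=Eu_0$, and let
\[
\ell(\xi)=\det\big[UF,\ E+(\xi-e_0)u_0^*\big].
\]
This is a linear function of $\xi\in\CC^n$. The affine function $D_s=\ell(e_0+sy)$ has almost surely exactly one zero, because $\ell(y)$ is the determinant for a neighbour and is almost surely nonzero. Put
\[
e_s=\frac{e_0+sy}{\sqrt{1+|s|^2}},\qquad y_s=\frac{y-\bar se_0}{\sqrt{1+|s|^2}},\qquad E_s=E+(e_s-e_0)u_0^* .
\]
Each $E_s$ is a neighbour of $E$, and $y_s$ is admissible for it in (\ref{core}). We have $D_s=(1+|s|^2)^{1/2}\ell(e_s)$. On the zero set of $D_s$ we have $\partial_sD_s=(1+|s|^2)^{-1/2}\ell(y_s)$. By Cramer's rule, $\ell(y_s)=(0,u_0)^*\adj[UF,E_s]\,y_s$. Therefore (\ref{KR}) with $\varphi=1$ reads
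\begin{equation}
1=\int_{\CC}\II\big(E_s,(0,u_0),y_s\big)\,\frac{d^2s}{(1+|s|^2)^2}\ \longrightarrow\ \pi\,\II_\infty .
\end{equation}
This proves the Proposition. $\square$

\subsection{Proof of Theorem 2}

The statements about (\ref{law}) and (\ref{Cval}) were proved in Section \ref{stab}. Put $Y=\A_zU\B$, and regard $p$ and $q$ as vectors supported in the first block. Then $\det Y=(\det U)^k\det(X-z)$ and $p^*Y^{-1}q=(Up)^*(X-z)^{-1}q$.

At each $z$ in the disc, build $F$, $E$ and $L=[UF,E]$ from the solution for finite $N$, as in (\ref{frame}). We have $\A S^{-1}L=[YK_B^{-1/2},0]$, so $\det L$ is a nonzero constant multiple of $\det Y$. The change of frame $S$ does not affect which null vectors are good. Hence (\ref{KR}) applies to $D_z=\det Y$, and the eigenvalues in the disc are almost surely simple. At such an eigenvalue,
\[
|(Up)^*P_iq|=\frac{|p^*\adj(Y)q|}{|\partial_z\det Y|}.
\]
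The pairs $(z,U)$ with $\det Y=\partial_z\det Y=0$ form a semialgebraic set which projects with finite fibres onto a null subset of $U(N)$. This set has dimension less than $N^2$, so it is null for the measure $\delta(\det Y)\,d^2z\,dU$. By (\ref{KR}), the left hand side of (\ref{iso}) is therefore
\[
\int|p^*\adj(Y)q|^2\,\delta(\det Y)\,dU .
\]
Finally, put $\eta=(K_B^{-1/2}p,0)$ and $y=SV\A^*K_A^{-1}q$. Then $\A S^{-1}y=q$, so $p^*Y^{-1}q=\eta^*L^{-1}y$. The last integral thus equals $\int|\eta^*\adj(L)y|^2\delta(\det L)\,dU$. Since
\[
|\eta|^2=p^*K_B^{-1}p,\qquad y^*\Gamma'y=q^*K_A^{-1}q,\qquad y^*\Gamma'E=0,
\]
the Proposition gives (\ref{iso}). This proves Theorem 2, and with Lemma 3 also Theorem 1. $\square$

\section{Examples}\label{examples}

We compute the correlator for the products considered in \cite{BJN}, and then show that (\ref{rule}) can fail. In the first two examples the average is over the relative rotation $U$, for almost every realization of the two factors. We write $z=re^{i\phi}$.

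For a circular element $c$, the standard cubic equation for the Green's function of a shifted circular element can be restated as follows. Let $\B=\binom1c$ and $W>0$. Then the second equation in (\ref{law}) holds if, for some $\beta>0$,
\begin{equation}
V^{-1}=\sqrt{\det W}\,\diag(\beta,1/\beta),\qquad\big((W+V^{-1})^{-1}\big)_{11}=\beta/\sqrt{\det W}.\label{circ}
\end{equation}
For a product of two circular elements, the first equation in (\ref{law}) is the same condition with $W$ and $V^{-1}$ exchanged. It is written in the coordinates $(\xi_2/z,\xi_1)$ of $\CC^2$, in which $\ker\A$ is the graph of $a$.

\subsection{Product of two Ginibre or two GUE matrices}

For two circular elements and $0<r<1$, both conditions hold with $\beta^2=1-r$ and
\[
W=\diag(r,\beta^2/r),\qquad V^{-1}=\diag(\beta^2,1).
\]
The $11$ entries of (\ref{law}) give $\tau(K_B^{-1})=1$ and $\tau(K_A^{-1})=\beta^2/r$. Therefore
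\begin{equation}
\OO_N(z)\to\frac{1-r}{\pi r}.\label{gin}
\end{equation}
The same $V,W$ solve (\ref{law}) for two semicircular elements. The off-diagonal entries vanish by parity, and the diagonal entries depend only on the laws of $|a|$ and $|b|$, which are unchanged. So (\ref{gin}) also holds for the product of two GUE matrices, away from the real axis.

\subsection{The lima\c{c}on}

Let $a=1+c_1$ and $b=1+c_2$, with free circular $c_1,c_2$. Consider the quadratic forms
\[
\xi^*V^{-1}\xi=\beta^2|\xi_1|^2+|\xi_2-\xi_1|^2,\qquad\xi^*W\xi=\frac{\beta^2|\xi_2|^2+|z\xi_1-\xi_2|^2}r .
\]
We apply (\ref{circ}) in the coordinates $(\xi_1,\xi_2-\xi_1)$ for $b$, and in the coordinates $(\xi_2/z,\xi_1-\xi_2/z)$ for $a$. With $t=1+r+\beta^2$, both conditions reduce to $t^2-t=2r(1+\cos\phi)$. Again $C=\beta^2/r$, so
\begin{equation}
\OO_N(z)\to\frac{\sqrt{1+8r(1+\cos\phi)}-1-2r}{2\pi r},\qquad0<r<1+2\cos\phi .
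\end{equation}
The quantity $\beta^2$ is the function whose vanishing gives the lima\c{c}on boundary in \cite{BJN}. The correlator of the product carries the additional factor $1/r$.

\subsection{The square of a Ginibre matrix}

Let $X$ be the square of one Ginibre matrix. It has the same limiting $*$-moments as the product of two independent ones \cite{HL}, so $C=(1-r)/r$. Its eigenvectors, however, are those of the Ginibre matrix itself, whose correlator at a point $w$ tends to $(1-|w|^2)/\pi$ \cite{CM,BD}. The map $z=w^2$ has two preimages and Jacobian $4r$. Hence
\[
\OO_N(z)\to\frac{1-r}{2\pi r}=\frac{C(z)}{2\pi}.
\]
This ensemble is unitarily invariant, so (\ref{rule}) cannot follow from invariance and large $N$ factorization alone. The reason is that $X-z$ splits into two factors, and this kind of reducibility is what (R1) is designed to exclude.

\section{Summary}

We have proved that the off-diagonal elements of the quaternionic Green's function give the eigenvector correlator for products and sums of arbitrary bounded matrices in Haar random relative position. The same holds for polynomials at regular points, and the value is obtained from the finite system (\ref{law}). The formula is universal because a determinant has degree one along a line of rank one perturbations, while the density of its zero is insensitive to such perturbations.

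Our results do not cover points where $C(z)=0$, such as the edge of the spectrum. They also do not cover symmetric points, where (\ref{rule}) already fails for a sum of two hermitian matrices. For polynomials other than sums and products, regularity is a hypothesis on the presentation, and it has to be checked in each case.

\end{document}
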